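# Soliton resolution and global attraction to solitary waves for generic nonlinear Klein–Gordon equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of bounded solutions of arbitrary size for undamped Klein–Gordon equations with a Baire-generic smooth nonlinearity. For the Lorentz-invariant equation $u_{tt}-\Delta u+u=f(u)$ in dimensions $3,4,5$, every bounded real radial solution splits into one stationary state, a free wave and a vanishing remainder. For the $U(1)$-invariant equation $\psi_{tt}-\Delta\psi+\psi=g(x,|\psi|^2)\psi$ with short-range $g$ in dimensions $1$ to $5$, every bounded solution, without any symmetry, is attracted to the set of solitary waves. The remainder tends to zero in local energy and in $\dot H^1$, and in the full energy norm in dimension five. In particular, generic equations of the first kind have no radial breathers of any amplitude.

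## 1. Introduction

### 1.1. Previous results

Komech's conjecture asserts that, for a *generic* Hamiltonian wave equation with symmetry group $G$, finite-energy solutions converge locally to orbits of one-parameter subgroups of $G$; see the survey [KKo]. The soliton resolution conjecture adds that the rest of the solution is a free wave. For Klein–Gordon equations, the best results known to us are the following.

* **Interactions of finite rank.** A. I. Komech and A. A. Komech proved global attraction to solitary waves for a point oscillator [KK1] and for the mean field interaction $\rho(x)F(\langle\rho,\psi\rangle)$ [KK2]. Kopylova [Ko] treated a point interaction in three dimensions. These proofs show that limit trajectories have compact time spectrum and then apply Titchmarsh's convolution theorem. For local nonlinearities of algebraic type, Comech [C] proved rigidity *assuming* that the time spectrum is compact.
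* **Unidentified attractors.** For Schrödinger equations in dimensions $d\ge5$, Tao [T] showed that bounded radial solutions approach a compact set after a free wave is subtracted. As noted in [KK2], this set was not identified with the solitary waves.
* **Restricted energy, or damping.** Nakanishi and Schlag [NS] classified the dynamics of the cubic equation in $\mathbb R^3$ up to energies slightly above the ground state. Burq, Raugel and Schlag [BRS] proved convergence of global radial solutions to equilibria when a damping term is added.
* **Breathers.** There are perturbative nonexistence results [Si, D, BMW, SW]. Gomide, Guardia, Seara and Zeng [GGSZ] excluded small single-bump breathers on the line for generic odd analytic nonlinearities. See [KM] for a recent account.

Radial soliton resolution is known for several *massless* equations, such as the energy-critical wave equation [DKM, JL] and the Skyrme model [J]. With a mass term, a localized solution can oscillate at frequencies inside the spectral gap, and those arguments do not exclude this.

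### 1.2. Results

Write $\Box=\partial_t^2-\Delta$, $\vec u=(u,u_t)$ and $\mathcal H=H^1(\mathbb R^d)\times L^2(\mathbb R^d)$. Fix $d\le5$ and $p\ge2$. If $d\ge3$, assume $p<q:=\frac{d+2}{d-2}$. If $d\le2$, put $q=p+1$.

A *bounded solution* is a solution given by the standard subcritical Cauchy theory [GV] that exists for all $t\ge0$ and is bounded in $\mathcal H$. A *free wave* is a finite-energy solution of $(\Box+1)v=0$. A remainder $e(t)=(e_0(t),e_1(t))$ is *negligible* if, as $t\to\infty$,

* $e(t)\to0$ in $H^1\times L^2$ of every ball, and $\nabla e_0(t)\to0$ in $L^2(\mathbb R^d)$;
* $e(t)\to0$ in $\mathcal H$ if $d=5$.

The first equation is
$$\Box u+u=f(u),\qquad u\text{ real and radial},\quad d\in\{3,4,5\}.\tag{A}$$
Let $\mathcal F$ be the Fréchet space of smooth $f:\mathbb R\to\mathbb R$ with $f(0)=f'(0)=0$, with $f''(0)=0$ if $d\le4$, and with all the norms
$$\|f\|_k=\max_{j\le k}\ \sup_u\ \langle u\rangle^{\min(j,2)-p}|f^{(j)}(u)|$$
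finite. For suitable $p$ it contains $u-\sin u$, as well as $u^3$ if $d=3$ and $u^2$ if $d=5$. All statements and proofs also hold with $\mathcal F$ replaced by its subspace of odd functions.

**Theorem A (soliton resolution).** *For every $f$ in a dense $G_\delta$ subset of $\mathcal F$ the following holds. For every bounded solution of (A) there are a solution $Q\in H^1$ of $-\Delta Q+Q=f(Q)$, possibly zero, and a free wave $v$ such that*
$$\vec u(t)=(Q,0)+\vec v(t)+e(t)$$
*with $e$ negligible.*

The second equation has no spatial symmetry:
$$\Box\psi+\psi=F(x,\psi),\qquad \psi\text{ complex},\quad 1\le d\le5.\tag{B}$$
Let $\mathcal G$ be the Fréchet space of smooth maps $F:\mathbb R^d\times\mathbb C\to\mathbb C$ of the form $F=g(x,|\psi|^2)\psi$, with $g$ real and with all the norms
$$\|F\|_k=\max_{|\gamma|\le k,\ j\le k}\ \sup_{x,\psi}\ \langle x\rangle^{3}\langle\psi\rangle^{\min(j,2)-p}|\partial_x^\gamma D_\psi^jF|$$
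finite. Let $\mathbf S\subset\mathcal H$ be the set of pairs $(\phi,-i\omega\phi)$ such that $\omega\in\mathbb R$ and $\phi(x)e^{-i\omega t}$ solves (B).

**Theorem B (global attraction).** *For every $F$ in a dense $G_\delta$ subset of $\mathcal G$, every bounded solution of (B) has the form*
$$\vec\psi(t)=\mathbf s(t)+\vec v(t)+e(t),$$
*where $\mathbf s(t)\in\mathbf S$, $v$ is a free wave and $e$ is negligible. In particular $\vec\psi(t)$ converges to $\mathbf S$ in the local energy seminorms.*

Suppose that $g(x,s)\le0$ for all $x$ and all $s\ge s_0$, as is the case on a nonempty open subset of $\mathcal G$. Then energy conservation bounds every solution, so Theorem B applies to all finite-energy data.

**Corollary C.** *For generic $f$ and $F$, every solution on $\mathbb R$ with precompact trajectory in $\mathcal H$ is stationary in case (A), and is a solitary wave in case (B). This covers all periodic and almost periodic solutions, of any amplitude.*

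These results have three limitations.

1. They decide nothing for an individual nonlinearity such as exactly $u^3$. Some genericity is necessary in Theorem B, since a linear equation with two bound states of different frequencies violates the conclusion.
2. For $d\le4$ we do not exclude a remainder of nonzero $L^2$ norm whose Fourier transform concentrates at the origin.
3. As in [KK1, KK2], Theorem B gives attraction to the set $\mathbf S$, not to a single orbit.

### 1.3. Method

As in [KK1, KK2], we study limits of time translates of a solution. These limits do not radiate, and for each size bound they form a compact set. By Baire's theorem, for a generic nonlinearity *every* nonradiating solution persists under *every* small perturbation of the nonlinearity.

A neighbourhood in $C^\infty$ controls only finitely many derivatives. We may therefore use perturbations that are nearly singular at a chosen amplitude. If the modulus of the solution varies in time, such a perturbation emits a high-frequency wave that can be computed. We show that nothing cancels this wave, which contradicts persistence.

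That breathers should not persist is a classical idea [Si, D, BMW]. Here it is proved without any knowledge of the solution being perturbed.

## 2. Nonradiating solutions

### 2.1. Linear theory

Put $\Lambda=\sqrt{1-\Delta}$ and
$$\|u\|_X=\sup_t\|\vec u(t)\|_{\mathcal H}+\sup_t\|u\|_{L^q([t,t+1];L^{2q})},$$
$$\|S\|_{Y^k}=\sum_{|\gamma|\le k}\sup_t\|\langle x\rangle^{3/2}\partial_x^\gamma S\|_{L^1([t,t+1];L^2)},\qquad Y=Y^0.$$
Call $u$ a *driven wave*, on $\mathbb R$ or on $[0,\infty)$, if $\vec u$ is bounded and continuous in $\mathcal H$ and its source $S=(\Box+1)u$ lies in $Y$. Strichartz estimates on unit intervals (Sobolev's inequality if $d\le2$) give $\|u\|_X\lesssim\sup_t\|\vec u\|_{\mathcal H}+\|S\|_Y$.

The function $z=u_t+i\Lambda u$ solves $z_t=i\Lambda z+S$. Every statement and definition concerning $z$ is understood to include its counterpart with $\Lambda$ replaced by $-\Lambda$. The two functions together determine $\vec u$.

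A *wave packet* is a function $e^{\pm it\Lambda}\varphi$ with $\hat\varphi\in C_c^\infty(\mathbb R^d\setminus\{0\})$. Nonstationary phase gives $\|\langle x\rangle^{-3/2}e^{it\Lambda}\varphi\|_2\le C_\varphi\langle t\rangle^{-3/2}$. Hence, for $t,t'$ of the same sign with $|t'|\ge|t|$,
$$|\langle e^{-it\Lambda}z(t)-e^{-it'\Lambda}z(t'),\varphi\rangle|\le C_\varphi\|S\|_Y\langle t\rangle^{-1/2}.\tag{2.1}$$
So $e^{-it\Lambda}z(t)$ has a weak limit at each infinite end of the time interval.

A driven wave on $\mathbb R$ is **nonradiating** if these limits vanish at both ends. By (2.1), a driven wave is nonradiating if it is a distributional limit of nonradiating waves whose sources are bounded in $Y$.

Fix a smooth radial cutoff equal to $1$ near the origin. Let $\Theta_\delta$ be the corresponding Fourier multiplier at frequency scale $\delta\le1$, and let $\Pi_\delta=1-\Theta_\delta$.

**Lemma 1.** (a) *If $w$ is nonradiating with source $S$, then $\iint SZ\,dx\,dt=0$ for every wave packet $Z$, and*
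$$\sum_{|\gamma|\le k}\|\partial_x^\gamma w\|_X\lesssim_k\sup_t\|\vec w(t)\|_{L^2\times H^{-1}}+\|S\|_{Y^k}.\tag{2.2}$$

(b) *Let $u$ be a driven wave on $[0,\infty)$ with source $S$. If $t_j\to\infty$ and $u(\cdot+t_j)$ converges in distributions to a driven wave $w$, then $w$ is nonradiating.*

(c) *There is a free wave $v$, depending only on $u$, with the following property. If in (b) the functions $\langle x\rangle^{3/2}S(\cdot+t_j)$ also converge in $L^1_{\rm loc}(\mathbb R;L^2)$, then $e_j=\vec u(t_j)-\vec v(t_j)-\vec w(0)$ satisfies $\Pi_\delta e_j\to0$ in $\mathcal H$ for every $\delta$. If moreover $d=5$ and $S\in L^\infty_tL^1_x$, then $e_j\to0$ in $\mathcal H$.*

*Proof.* The orthogonality in (a) follows by integrating $\frac d{dt}\langle e^{-it\Lambda}z,\varphi\rangle$ over $\mathbb R$.

For (b), let $z_\infty$ be the weak limit of $e^{-it\Lambda}z(t)$. The function $e^{-it\Lambda}z(t+t_j)$ equals $e^{it_j\Lambda}z(0)$ at $t=-t_j$ and has the weak limit $e^{it_j\Lambda}z_\infty$ at $+\infty$. Both tend weakly to zero as $j\to\infty$. Applying (2.1) to the translates proves (b).

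For the remaining assertions we use a translation representation in the manner of Lax and Phillips. With $\mu=\sqrt{\omega^2-1}$, define an isometry $J:L^2(\mathbb R^d)\to L^2(\mathbb R\times S^{d-1})$ by
$$J\varphi(y,\theta)=(2\pi)^{-1/2}\int_1^\infty e^{-i\omega y}\hat\varphi(\mu\theta)(\omega\mu^{d-2})^{1/2}\,d\omega .$$
Then $Je^{it\Lambda}\varphi(y)=J\varphi(y-t)$. For $0\le\sigma\le2$,
$$\|\langle y\rangle^\sigma J\Pi_\delta\varphi\|_2\lesssim_\delta\|\langle x\rangle^\sigma\varphi\|_2 .$$
For $\sigma=2$ this follows by differentiating twice in $\omega$, because $\mu\gtrsim\delta$ on the support. The other cases follow by interpolation.

Let $v$ be the free wave corresponding to $e^{it\Lambda}z_\infty$, and put $\zeta=z-e^{it\Lambda}z_\infty$. Then
$$\zeta(t)=-\int_t^\infty e^{i(t-s)\Lambda}S(s)\,ds=e^{it\Lambda}\zeta(0)+\int_0^te^{i(t-s)\Lambda}S(s)\,ds,\tag{2.3}$$
where the first integral converges weakly. With $H(s,\cdot)=J\Pi_\delta S(s)$ we get
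$$J\Pi_\delta\zeta(t)(y)=\begin{cases}-\int_t^\infty H(s,y+s-t)\,ds,&y>0,\\[2pt] J\Pi_\delta\zeta(0)(y-t)+\int_0^tH(s,y+s-t)\,ds,&y<0.\end{cases}$$
On the indicated half-line, each integrand has $L^2$ norm $\lesssim\langle s-t\rangle^{-3/2}\|\langle x\rangle^{3/2}S(s)\|_2$. The term containing $\zeta(0)$ tends to zero in $L^2(y<0)$ as $t\to\infty$.

For a nonradiating wave the same formula holds with $\zeta=z$ and with the second line replaced by $\int_{-\infty}^t$. Hence $\|\Pi_\delta z(t)\|_2\lesssim_\delta\|S\|_Y$. Apply this to difference quotients, bound the low frequencies by the $L^2\times H^{-1}$ norm, and use the Strichartz estimate. This gives (2.2). Comparing the formula for $u$ at time $t_j$ with the formula for $w$ at time $0$ gives $\Pi_\delta e_j\to0$.

For $d=5$ we pair the two expressions in (2.3), as in [T]. Since $e^{-it\Lambda}\zeta(t)\rightharpoonup0$ and $\|\Theta_\delta^2e^{i\tau\Lambda}\|_{L^1\to L^\infty}\lesssim\min(\delta^5,|\tau|^{-5/2})$,
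$$\limsup_{t\to\infty}\|\Theta_\delta\zeta(t)\|_2^2\lesssim\int_0^\infty\tau\min(\delta^5,\tau^{-5/2})\,d\tau\lesssim\delta .$$
Letting $\delta\to0$ finishes the proof. ∎

### 2.2. Regularity, limits and persistence

In this subsection $F(x,u)$ denotes either nonlinearity. Let $\mathcal B_n$ be the set of functions on $\mathbb R^{1+d}$ with $\|u\|_X\le n$, real and radial in case (A). With the topology of $L^2_{\rm loc}$ it is compact and metrizable.

In case (A), put $r=|x|$ and $\nu=(d-1)/2$. The radial Sobolev inequality gives $|\partial_x^\gamma u|\lesssim r^{-\nu}\|u\|_{H^{|\gamma|+1}}$ for $r\ge1$. The vanishing of $f$ at $0$ gives
$$|f^{(j)}(y)|\,r^{-(j-1)\nu}\lesssim r^{-2}\qquad(j\ge1,\ r\ge1,\ |y|\lesssim r^{-\nu}).\tag{2.4}$$
Thus each term of a chain rule expansion of $f(u)$ carries a weight $\langle x\rangle^{-2}$, provided all but one of its factors obey the radial Sobolev bound. In case (B) this weight is part of the hypothesis. In both cases $|F(x,u)|\lesssim\langle x\rangle^{-2}(|u|+|u|^p)$ on $\mathcal B_n$, so solutions in $\mathcal B_n$ are driven waves.

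In case (A), the function $U=r^\nu u$ solves
$$U_{tt}-U_{rr}+U=G:=r^\nu f(u)-\nu(\nu-1)r^{-2}U.\tag{2.5}$$
Fix a smooth $\chi_0$ with $\chi_0(r)=0$ for $r\le1/2$ and $\chi_0(r)=1$ for $r\ge1$. Then $V=\chi_0U$ is a driven wave in one space dimension.

Let $\mathcal N_n(F)$ be the set of nonradiating solutions in $\mathcal B_n$. In case (A) we also require $V$ to be nonradiating. The set of pairs $(F,u)$ with $u\in\mathcal N_n(F)$ is closed.

**Lemma 2.** *Let $k\ge3$ and $u\in\mathcal N_n(F)$. Then $\vec u$ is bounded in $H^{k+1}\times H^k$, and $u$ is bounded in $H^{k+1}$ of all unit balls of $\mathbb R^{1+d}$. The bounds depend only on $k$, $n$ and $\|F\|_k$. In particular $n$ and $\|F\|_8$ control $\|u\|_{C^5(\mathbb R^{1+d})}$.*

*Proof.* Let $\tilde u$ be a spatial translate of $u$ by at most $1$, and let $D$ be the corresponding difference quotient. Suppose that $w$ is nonradiating and
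$$|(\Box+1)w|\lesssim\langle x\rangle^{-2}\big[(1+|u|+|\tilde u|)^{p-1}|w|+m+m^p\big],\tag{2.6}$$
where $m\ge0$ is bounded in $L^\infty L^2\cap L^qL^{2q}$ on unit time intervals. Since $p<q$, on these intervals $\|w\|_{L^pL^{2p}}\lesssim\|w\|_{L^\infty L^2}^\theta\|w\|_X^{1-\theta}$ for some $\theta>0$. Hölder's inequality, (2.2) and absorption give
$$\|w\|_X\lesssim1+\sup_t\|\vec w\|_{L^2\times H^{-1}}.$$

First take $w=Du$, for which (2.6) holds with $m=|u|+|\tilde u|$. This bounds $\nabla u$ in $X$. Next take $w=D\partial_iu$. By (2.4) and $p\ge2$, (2.6) holds with $m=|u|+|\tilde u|+|Du|+|\nabla\tilde u|$. This bounds $\nabla^2u$ in $X$. So $u$ is bounded in $H^3$, which embeds in $L^\infty$.

If $u$ is bounded in $H^j$ with $3\le j\le k$, Moser's inequality and (2.4) bound $F(x,u)$ in $Y^j$. Then (2.2) bounds $\vec u$ in $H^{j+1}\times H^j$. Higher time derivatives are obtained from the equation. ∎

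**Lemma 3.** *For every bounded solution $u$ there are an integer $n$ and a free wave $v$ with the following property. Every sequence $t_j\to\infty$ has a subsequence along which $u(\cdot+t_j)\to w\in\mathcal N_n(F)$ and $\vec u(t_j)-\vec v(t_j)-\vec w(0)$ is negligible.*

*Proof.* The local existence time and the local Strichartz norms are controlled by the $\mathcal H$ norm. Hence $\|u\|_X\le n$ on $[0,\infty)$ for some $n$. A subsequence of translates converges in $L^2_{\rm loc}$, and by interpolation locally in $L^pL^{2p}$. The sources carry the weight $\langle x\rangle^{-2}$, so they converge as required in Lemma 1(c).

Lemma 1(b), applied to $u$ and in case (A) also to $V$, shows that the limit lies in $\mathcal N_n(F)$. For $d=5$ the source is bounded in $L^1_x$, since it is dominated by $u^2+|u|^p$ or by $\langle x\rangle^{-3}(|u|+|u|^p)$.

Now apply Lemma 1(c). It remains to treat $\Theta_\delta e_j$ when $d\le 4$. The gradient of its first component is $O(\delta)$ in $L^2$. Also $e_j\rightharpoonup0$, so $\Theta_\delta e_j\to0$ in local energy. ∎

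The next lemma is an instance of Fort's theorem on semicontinuous maps [F].

**Lemma 4 (persistence).** *There is a dense $G_\delta$ set $\mathcal R$ of nonlinearities with the following property. If $F\in\mathcal R$, $u\in\mathcal N_n(F)$, and $\mathcal U$ is a neighbourhood of $u$ in $\mathcal B_n$, then $\mathcal N_n(\tilde F)\cap\mathcal U\ne\emptyset$ for all $\tilde F$ near $F$.*

*Proof.* For each $n$ take a countable family of closed subsets of $\mathcal B_n$ that contains arbitrarily small neighbourhoods of every point. For a member $E$ of this family, the set $A_E=\{F:\mathcal N_n(F)\cap E\ne\emptyset\}$ is closed by compactness. Its boundary is therefore nowhere dense. Let $\mathcal R$ be the complement of all these boundaries. If $F\in\mathcal R$ and $u\in E\subset\mathcal U$, then $F$ is an interior point of $A_E$. ∎

## 3. Proof of Theorem B

By Lemma 3, it suffices to prove the following.

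**Proposition 5.** *In case (B), if $F\in\mathcal R$, then every $\psi\in\mathcal N_n(F)$ is a solitary wave.*

### 3.1. The modulus does not depend on time

Suppose that $\partial_t|\psi|^2\ne0$ at $(t_0,x_0)$. Then $\rho_0=|\psi(t_0,x_0)|^2>0$.

By Lemmas 2 and 4 and interpolation, there is $K\ge8$ with the following property. Whenever $\|\tilde F-F\|_K$ is small enough, some $\tilde\psi\in\mathcal N_n(\tilde F)$ satisfies $|\tilde\psi(\tilde t,x_0)|^2=\rho_0$ at a time $\tilde t$, with $\partial_t|\tilde\psi|^2(\tilde t,x_0)$ bounded away from zero.

Choose an odd integer $M\ge2K+d$. Let $a\in C_c^\infty(\mathbb R^d)$ and $b\in C_c^\infty(\mathbb R)$ be nonnegative, nonzero and supported in the unit balls. Put
$$h_\lambda(x,\psi)=\lambda^{d/2-M}a\big(\lambda(x-x_0)\big)\,b\big(\lambda(|\psi|^2-\rho_0)\big)\,\psi .$$
Then $h_\lambda\in\mathcal G$ and $\|h_\lambda\|_K\to0$ as $\lambda\to\infty$. We obtain solutions $\psi_\lambda\in\mathcal N_n(F+h_\lambda)$ and times $t_\lambda$ as above. The $\psi_\lambda$ are smooth, and uniformly bounded in $L^\infty H^{K+1}\cap C^5$. Write $\rho=|\psi_\lambda|^2$. All constants below are independent of $\lambda$.

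*Step 1: $\vec\psi_\lambda$ is bounded in $H^{M+1}\times H^M$.* Suppose that $\psi_\lambda$ is bounded in $H^k$, where $K<k\le M$. Expand $\partial_x^\gamma[h_\lambda(x,\psi_\lambda)]$ for $|\gamma|\le k$. Consider a term in which $a$ and $b$ are differentiated $j$ times in total. It has the prefactor $\lambda^{d/2-M+j}$, is supported in $|x-x_0|\le1/\lambda$, and contains derivatives of $\psi_\lambda$ of order at most $\min(k,k-j+1)$.

If $j\ge4$, these derivatives are bounded, and the term is $O(\lambda^{j-M})$ in $L^2$. If $j\le3$, Moser's inequality bounds it in $L^2$ by $C\lambda^{d/2+3-M}\le C$. So the full source is bounded in $Y^k$, and (2.2) advances the induction.

*Step 2: one more time derivative.* Expand $\partial_t\partial_x^\gamma[h_\lambda(x,\psi_\lambda)]$ for $|\gamma|\le M$ in the same way. The terms with $j\le M$ are $O(1)$ in $L^2$. In a term with $j=M+1$ the time derivative falls on $b$, so the term is bounded pointwise by
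$$C\lambda^{d/2+1}|\rho_t|\,\mathbf 1_{|x-x_0|\le1/\lambda}\,\mathbf 1_{|\rho-\rho_0|\le1/\lambda}.$$
Let $\Phi$ be the primitive of $\mathbf 1_{[\rho_0-1/\lambda,\rho_0+1/\lambda]}$ with $0\le\Phi\le2/\lambda$. For fixed $x$, on any unit time interval,
$$\int\rho_t^2\,\mathbf 1_{|\rho-\rho_0|\le1/\lambda}\,dt=\big[\rho_t\Phi(\rho)\big]-\int\rho_{tt}\Phi(\rho)\,dt=O(1/\lambda).$$
Hence $\|\partial_t[h_\lambda(x,\psi_\lambda)]\|_{Y^M}\lesssim\lambda^{1/2}$. By Step 1, $\partial_t[F(x,\psi_\lambda)]$ is bounded in $Y^M$. Applying (2.2) to difference quotients in time gives $\|\partial_t\psi_\lambda\|_{L^\infty H^{M+1}}\lesssim\lambda^{1/2}$. Together with Step 1 this yields
$$\|\partial_t[F(x,\psi_\lambda)]\|_{Y^{M+1}}\lesssim\lambda^{1/2}.\tag{3.1}$$

*Step 3: detecting the radiation.* For $\varphi\in C_c^\infty(\mathbb R^d\setminus\{0\})$, consider the wave packet
$$Z_\lambda(t,x)=\int e^{i\lambda\xi\cdot(x-x_0)+i(t-t_\lambda)\langle\lambda\xi\rangle}\varphi(\xi)\,d\xi .$$
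Its $L^2_x$ norm is $O(\lambda^{-d/2})$. For $|x-x_0|\le|t-t_\lambda|/2$ it is $O(\langle\lambda(t-t_\lambda)\rangle^{-N})$ for every $N$. Hence
$$\|\langle x\rangle^{-3/2}Z_\lambda(t)\|_2\lesssim\lambda^{-d/2}\langle t-t_\lambda\rangle^{-3/2}.$$
We can write $Z_\lambda=\lambda^{-M-2}\partial_t\Delta^{(M+1)/2}\tilde Z_\lambda$, where $\tilde Z_\lambda$ has the same form and the same bounds. Integration by parts and (3.1) give
$$\iint F(x,\psi_\lambda)Z_\lambda=O(\lambda^{-M-d/2-3/2}).\tag{3.2}$$

Pass to a sequence $\lambda\to\infty$ along which $(\psi_\lambda,\rho_t,\nabla\rho)(t_\lambda,x_0)$ converges to some $(\psi_*,\kappa,\eta)$. Then $\psi_*\ne0$ and $\kappa\ne0$. Substitute $x=x_0+y/\lambda$ and $t=t_\lambda+\tau/\lambda$. Dominated convergence gives
$$\lambda^{M+d/2+1}\iint h_\lambda(x,\psi_\lambda)Z_\lambda\longrightarrow\psi_*\int\varphi(\xi)\Big(\iint a(y)\,b(\kappa\tau+\eta\cdot y)\,e^{i(\xi\cdot y+|\xi|\tau)}\,dy\,d\tau\Big)d\xi .$$
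The inner integral is continuous in $\xi$ and positive at $\xi=0$. We can therefore choose $\varphi$ so that the limit is nonzero. Together with (3.2), this contradicts the identity $\iint(F+h_\lambda)(x,\psi_\lambda)Z_\lambda=0$ of Lemma 1(a). Thus $|\psi|$ does not depend on $t$.

### 3.2. A single frequency

This step is a form of the Titchmarsh argument of [KK1, KK2, C]. We now have $\psi_{tt}+L\psi=0$, where $L=-\Delta+1+V_0(x)$ and $V_0$ is real and $O(\langle x\rangle^{-3})$. The set $\{\psi(t)\}$ is precompact in $L^2$, because it is bounded in $H^1$ and has a fixed modulus.

By Kato's theorem [Ka], $L$ has no eigenvalues in $(1,\infty)$. The spectral projection of $\psi(t)$ to this interval has the form $e^{it\sqrt L}\psi_++e^{-it\sqrt L}\psi_-$. By Wiener's theorem and precompactness, its squared norm has time average zero. This average equals $\|\psi_+\|^2+\|\psi_-\|^2$, so $\psi_\pm=0$.

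Hence $\psi(t)$ lies in the spectral subspace $E$ of $(-\infty,1]$. The spectrum there is countable, so $E$ is spanned by eigenfunctions. The operator $L$ is bounded on $E$, and by elliptic regularity $E$ embeds in the bounded continuous functions.

It follows that $\psi(\cdot,x)$ is entire of exponential type for each $x$. The identity $\psi(t,x)\overline{\psi(\bar t,x)}=|\psi(0,x)|^2$ extends to complex $t$. So where $\psi(0,x)\ne0$ this entire function has no zeros, and Hadamard's theorem gives $\psi(t,x)=\psi(0,x)e^{-i\omega(x)t}$ with $\omega(x)$ real.

Take a ball on which $\psi(0,\cdot)\ne0$; if there is none, $\psi=0$. Since $\nabla\psi$ is bounded, $\omega$ is constant on this ball. Then $\psi(t)-e^{-i\omega t}\psi(0)\in E$ vanishes on the ball. The elements of $E$ that vanish on the ball form a closed $L$-invariant subspace, which is therefore spanned by eigenfunctions. By elliptic unique continuation it is zero. This proves Proposition 5 and Theorem B. ∎

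## 4. Rigidity for the Lorentz-invariant equation

**Proposition 6.** *In case (A), if $f\in\mathcal R$, then every $u\in\mathcal N_n(f)$ is stationary.*

It suffices to show that $u(t,0)$ is constant. Indeed, $w=u_t$ then satisfies $w=w_r=0$ on the axis $r=0$, and
$$w_{rr}+\frac{d-1}rw_r=w_{tt}+(1-f'(u))w.$$
For any $T$, the quantity $E(r)=\int_{|t|<T-r}(w_r^2+w_t^2+w^2)\,dt$ satisfies $E'\le CE$, because the term with $1/r$ has a favourable sign. Since $E(0)=0$, we get $w=0$.

A perturbation of $f$ cannot be localized in space. We will instead make $f$ singular at one level $|u|=c$. This creates singularities on the light rays that are tangent to the level set. The main difficulty is to prevent different tangencies from cancelling each other.

### 4.1. Smoothness in the exterior

**Lemma 7.** *Let $u\in\mathcal B_n$, and suppose that $V=\chi_0r^\nu u$ is nonradiating. Suppose that $u$ solves (A) for $r>R_0\ge1$, with $f\in\mathcal F$. Then $u$ is smooth for $r>R_0$, whatever equation it solves for $r\le R_0$.*

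*Proof.* Put $\mu(\omega)=\omega\sqrt{1-\omega^{-2}}$ for $|\omega|>1$. For $r_0>R_0$ and $\hat\theta\in C_c^\infty(\{|\omega|>1\})$, let
$$Z(t,r)=\frac{\sin\big((r-r_0)\mu(D_t)\big)}{\mu(D_t)}\,\theta(t).$$
This is a sum of one-dimensional wave packets, and $Z=0$, $Z_r=\theta$ at $r=r_0$. As $t\to\pm\infty$, each packet with a definite direction of motion concentrates in $L^2$ on one side of $r_0$. Since $V$ is nonradiating, it follows that $\int_{r>r_0}(V_tZ-VZ_t)\,dr\to0$. Green's formula for (2.5) therefore gives
$$\int U(t,r_0)\theta(t)\,dt=-\int_{r_0}^\infty\!\!\int GZ\,dt\,dr.\tag{4.1}$$

Let $\vartheta(\omega)$ be smooth and even, equal to $0$ for $|\omega|\le2$ and to $1$ for $|\omega|\ge3$. The function $m_y=\vartheta\,\frac\omega\mu\, e^{iy(\mu-\omega)}-1$ satisfies
$$|m_y|\lesssim\min(1,\langle y\rangle/|\omega|),\qquad|m_y'|\lesssim\langle y\rangle\langle\omega\rangle^{-2}.$$
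Hence $\|\check m_y\|_1\lesssim\|m_y\|_2^{1/2}\|m_y'\|_2^{1/2}\lesssim\langle y\rangle^{3/4}$. So the multiplier $\vartheta\,\omega\sin(y\mu)/\mu$ has norm $O(\langle y\rangle^{3/4})$ on $L^1(\mathbb R)$. By (4.1), duality, and Bernstein's inequality for the low frequencies,
$$\|U(\cdot,r_0)\|_{W^{k+1,\infty}}\lesssim\|U(\cdot,r_0)\|_{\infty}+\int_{r_0}^\infty\langle r-r_0\rangle^{3/4}\|G(\cdot,r)\|_{W^{k,\infty}}\,dr .$$
The function $U$ is bounded for $r>R_0$. If $U(\cdot,r)$ is bounded in $W^{k,\infty}$ uniformly in $r>R_0$, then (2.4) gives $\|G(\cdot,r)\|_{W^{k,\infty}}\lesssim r^{-2}$. By induction all time derivatives of $U$ are bounded. Equation (2.5) gives the derivatives in $r$. ∎

### 4.2. Contacts

In the null coordinates $\alpha=t+r$, $\beta=t-r$, the equation reads
$$4u_{\alpha\beta}=\frac{d-1}r(u_\alpha-u_\beta)-u+f(u).\tag{4.2}$$
Differentiating in $\beta$ shows that
$$u_\beta=u_{\beta\beta}=u_{\alpha\beta}=0\quad\Longrightarrow\quad u_{\alpha\beta\beta}=\frac{d-1}{8r^2}\,u_\alpha .\tag{4.3}$$

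The *ray* $\gamma_s$ consists of the incoming half $\{\alpha=s\}$, the vertex $(t,r)=(s,0)$, and the outgoing half $\{\beta=s\}$.

Let $c>0$ be a regular value of $|u|$. A point of the level set $\{|u|=c\}$ is an *incoming contact* if $u_\beta=0$ there. It is *quadratic* if $u_{\beta\beta}\ne0$, and *cubic* if $u_{\beta\beta}=0\ne u_{\beta\beta\beta}$. *Outgoing contacts* are defined by exchanging $\alpha$ and $\beta$, and statements about them follow by time reversal. A contact *belongs to* the ray that is tangent to the level curve there. Contacts do not lie on the axis, where $u_\alpha=u_\beta$.

Near an incoming contact the level curve is a graph $\alpha=A(\beta)$. Quadratic and cubic contacts are the simple and double zeros of $A'$. In particular they are isolated.

**Lemma 8.** *Let $u$ be a smooth solution of (A). Almost every $c>0$ is a regular value of $|u|$ all of whose contacts are quadratic or cubic.*

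*Proof.* Consider a point where $u_\beta=u_{\beta\beta}=u_{\beta\beta\beta}=0$ and $u_\alpha\ne0$. If $u_{\alpha\beta}\ne0$, then $\{u_\beta=0\}$ is a smooth curve near this point. Otherwise $\{u_{\beta\beta}=0\}$ is one, by (4.3). In either case the curve contains all nearby points of the kind considered, and it is tangent to $\partial_\beta$ at each of them. These points are thus critical points of $u$ restricted to the curve. Apply Sard's theorem to $u$ and to its restrictions to countably many such curves. ∎

### 4.3. A singular nonlinearity with a stable pattern of contacts

Suppose from now on that $f_0\in\mathcal R$, $u_0\in\mathcal N_n(f_0)$, and that $u_0(t,0)$ is not constant. We will reach a contradiction.

**Lemma 9.** *There are $f\in\mathcal F$, an even integer $K\ge8$, numbers $\varepsilon,c,R>0$ and $T\ge10R$, and a radial function $u\in H^{K+1}_{\rm loc}(\mathbb R^{1+d})$ such that*
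$$\Box u+u=f_*(u),\qquad f_*=f+\varepsilon h,\qquad h(y)=\operatorname{sgn}(y)\,\chi(|y|)\,\frac{(|y|-c)_+^K}{K!},$$
*where $\chi\in C_c^\infty(0,\infty)$ equals $1$ near $c$. Moreover, with $W=\{r\le R,\ |t|\le T\}$:*

1. *$u$ is smooth and $|u|<c$ for $r>R-1$.*
2. *Every $c'$ near $c$ is a regular value of $|u|$ in $W$. Its contacts in $W$ are points $P_1(c'),\dots,P_N(c')$ depending continuously on $c'$. Each has a fixed type: incoming or outgoing, and quadratic or cubic. At least one $P_j(c)$ has $|t|\le2R$.*
3. *If two of the $2N$ numbers $\alpha(P_j(c'))$, $\beta(P_j(c'))$ agree for $c'=c$, then they agree for all $c'$ near $c$.*

*Proof.* Choose a level $c_0$ as in Lemma 8 that $|u_0|$ attains on the axis. After a time translation, it is attained at $t=0$. Choose $R\ge3$ such that every function in $\mathcal B_n$ has modulus less than $c_0/2$ for $r\ge R-1$. Choose $T\ge10R$ such that no contact of level $c_0$ has $|t|=T$.

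Let $u$ be radial and let $(u,c)$ be close to $(u_0,c_0)$ in $C^4(W)\times\mathbb R$. Then $c$ is a regular value in $W$. Its contacts avoid the boundary of $W$, are quadratic or cubic, and are bounded in number.

One of these contacts has $|t|\le2R$. Indeed, a level curve leaves the axis near $t=0$ as a graph $t=\tau(r)$ with $\tau'(0)=0$. It continues as a graph while $|\tau'|\le1$, and it cannot reach $r=R$. So there is a first point where $|\tau'|=1$, and this point is a contact.

Consider the nonempty space of triples $(f,u,c)$ with $f\in\mathcal R$, $u\in\mathcal N_n(f)$ and $(u,c)$ in such an open neighbourhood of $(u_0,c_0)$. Give it the topology of $\mathcal F\times\mathcal B_n\times\mathbb R$. By Lemma 2, $u\in C^4(W)$ depends continuously on the triple. We pass three times to a nonempty open subset.

* Quadratic contacts survive small perturbations. Restrict to the triples for which their number is maximal.
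* Every cubic contact of a nearby triple is close to a cubic contact of the given triple, and there is at most one near each. Restrict to the triples for which the number of cubic contacts is minimal. Now all contacts move continuously and keep their types.
* Non-equalities between the null coordinates of the contacts survive small perturbations. Restrict to the triples for which the number of equalities is minimal. Now the equalities survive too.

Fix a triple $(f,u^\sharp,c)$ in the final set. Choose a small neighbourhood
$$\{\|\tilde f-f\|_K<\delta\}\times\mathcal U\times I$$
of it, in which all triples have the same pattern of contacts and equalities. By Lemma 4 we may increase $K$ and decrease $\delta$ so that $\mathcal N_n(\tilde f)$ meets $\mathcal U$ for all these $\tilde f$. We take $K\ge8$ even.

The function $h$ belongs to $W^{K,\infty}$. So it has smooth odd mollifications $h_i\to h$, vanishing near $0$, with $\|h_i\|_K\le C$. Fix $0<\varepsilon<\delta/(2C)$. Choose $f_i\in\mathcal R$ with $\|f_i-f-\varepsilon h_i\|_K\to0$, and then $u_i\in\mathcal N_n(f_i)\cap\mathcal U$.

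By Lemma 2, the $u_i$ are bounded in $H^{K+1}_{\rm loc}\cap C^5$. A subsequence converges in $C^4_{\rm loc}$ to a solution $u\in\mathcal B_n\cap H^{K+1}_{\rm loc}$ of the equation with $f_*$, and $\chi_0r^\nu u$ is nonradiating. Since $f_*=f$ on $[-c,c]$, Lemma 7 gives property 1.

For each $c'\in I$, the pattern of $(u_i,c')$ passes to $(u,c')$. Simple zeros of $A'$ and non-equalities are preserved because the neighbourhood is small. Near a cubic contact $A'''$ stays away from zero, so the limit $A'$ has a double zero and no other zero. Equalities are closed conditions. This gives properties 2 and 3. ∎

### 4.4. The solution of Lemma 9 cannot exist

Put $a=|u|$ and $U=r^\nu u$. The symbol $\equiv$ denotes equality modulo a locally Lipschitz function. Fix a contact of level $c$ with $|t|\le2R$, and let $\gamma_s$ be its ray. All the rays used below stay in the interior of the time range of $W$ while $r\le R$, because $T\ge10R$.

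**Step 1: the derivatives of order $K+1$.** For $r>0$ we have
$$4U_{\alpha\beta}=r^\nu f_*(u)-U-\nu(\nu-1)r^{-2}U .$$
If $U\in W^{k,\infty}_{\rm loc}$ with $k\le K$, then so is the right side. Integrating along characteristics from $r=R$, where $U$ is smooth, gives $U\in W^{k+1,\infty}_{\rm loc}$. Hence $U\in W^{K+1,\infty}_{\rm loc}$ and $U_{\alpha\beta}\in W^{K,\infty}_{\rm loc}$ for $r>0$.

So all derivatives of $U$ of order at most $K+1$ are locally Lipschitz, except possibly
$$D_{\rm in}=\partial_\alpha^{K+1}U,\qquad D_{\rm out}=\partial_\beta^{K+1}U .$$
Differentiating the equation $K$ times gives $\partial_\beta D_{\rm in}\equiv m_{\rm in}$ and $\partial_\alpha D_{\rm out}\equiv m_{\rm out}$, where
$$m_{\rm in}=\tfrac\varepsilon4r^\nu\operatorname{sgn}(u)\,\mathbf 1_{a>c}\,u_\alpha^K,\qquad m_{\rm out}=\tfrac\varepsilon4r^\nu\operatorname{sgn}(u)\,\mathbf 1_{a>c}\,u_\beta^K .$$
Therefore
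$$D_{\rm in}(\alpha,\beta)\equiv\int_{\alpha-2R}^\beta m_{\rm in}(\alpha,\beta')\,d\beta',\qquad D_{\rm out}(\alpha,\beta)\equiv-\int_\alpha^{\beta+2R}m_{\rm out}(\alpha',\beta)\,d\alpha'.\tag{4.4}$$

Each half-ray meets $\{a=c\}$ in finitely many points. So these integrals are continuous, and $u\in C^{K+1}$ off the axis. Transversal crossings of the level set contribute Lipschitz terms. Thus $D_{\rm in}$ is Lipschitz near a point if no contact of level $c$ belongs to the incoming half-ray through that point. The same holds for $D_{\rm out}$ and the outgoing half-ray.

**Step 2: the level of a contact as a function of its ray.** Let $P_j$ be an incoming contact. We claim that the points $P_j(c')$ form a curve $\beta=b(\alpha)$, and that $\ell_j(\alpha)=a(\alpha,b(\alpha))$ is a $C^{K+1}$ function with $\ell_j'=a_\alpha\ne0$. We also claim that, along this curve,
$$\ell_j^{(K+1)}\equiv\partial_\alpha^{K+1}a\equiv\operatorname{sgn}(u)\,r^{-\nu}D_{\rm in}.\tag{4.5}$$
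For outgoing contacts the same holds with $\alpha$ and $\beta$ exchanged and with $D_{\rm out}$ in place of $D_{\rm in}$. The second relation in (4.5) is immediate from Step 1.

*Cubic contacts.* The equation $u_{\beta\beta}=0$ defines a curve $\beta=b(\alpha)$, along which $a$ is strictly monotone near $P_j(c)$. By property 2, the points $P_j(c')$ lie on this curve and hence fill an arc of it. So $u_\beta=0$ on the arc, and differentiating along it gives $u_{\alpha\beta}=0$.

Now $u_{\alpha\beta}\in W^{K,\infty}_{\rm loc}$ by (4.2), and $\partial_\beta u_{\alpha\beta}\ne0$ by (4.3). The implicit function theorem gives $b\in W^{K,\infty}$. On the arc, $\ell_j'=a_\alpha$ and $\ell_j''=a_{\alpha\alpha}$. Differentiating $K-1$ more times proves the claim, because $b^{(K-1)}$ and the mixed derivatives of $a$ are Lipschitz.

*Quadratic contacts.* The equation $a_\beta=0$ defines a curve $\beta=b(\alpha)$ with $b\in C^K$. Then $\ell_j'=a_\alpha(\alpha,b(\alpha))\in C^K$, so $\ell_j\in C^{K+1}$. Differentiate this identity and the identity $a_\beta(\alpha,b(\alpha))=0$, each $K$ times:
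$$\ell_j^{(K+1)}\equiv\partial_\alpha^{K+1}a+a_{\alpha\beta}\,b^{(K)},\qquad a_{\beta\beta}\,b^{(K)}\equiv-(b')^K\,\partial_\beta^{K+1}a .$$
It remains to show that $b^{(K)}$ is Lipschitz. If no contact of level $c$ belongs to the outgoing half-ray through $P_j(c)$, this follows from the second relation and Step 1.

Otherwise some outgoing contact satisfies $\beta(P_l(c))=\beta(P_j(c))$. By property 3 this equality holds for all nearby levels, that is, $b=\ell_l^{-1}\circ\ell_j$. We have already shown that all the functions $\ell_i$ are $C^{K+1}$ with nonzero derivative. Hence $b\in C^{K+1}$, and the claim follows.

**Step 3: passage through the axis.** Suppose that no contact of level $c$ belongs to the outgoing half of $\gamma_s$. We claim that, for almost every $\beta_0<s$ close to $s$,
$$D_{\rm in}(s+\tau,\beta_0)-D_{\rm in}(s-\tau,\beta_0)=o(|\tau|^{1/2})\qquad(\tau\to0).\tag{4.6}$$

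Let $w=\partial_t^{K+1}u\in L^2_{\rm loc}(\mathbb R^{1+d})$. Off the axis, $r^\nu w\equiv D_{\rm in}+D_{\rm out}$. No contact of level $c$ belongs to a ray $\gamma_{s'}$ with $s'\ne s$ close to $s$. So by Step 1, $w$ is Lipschitz near each point of the outgoing half of $\gamma_s$ that is close to the vertex.

If $a\ne c$ at the vertex, then $\Box w\in L^2$ near the vertex, and we put $\tilde w=w$. If $a=c$ at the vertex, then $a_t\ne0$ and $\nabla a=0$ there. Nearby,
$$\Box w-\varepsilon\operatorname{sgn}(u)\,a_t^{K+1}\,\delta(a-c)\in L^2 .$$
In this case we put
$$\tilde w=w-\frac{\varepsilon\operatorname{sgn}(u)\,a_t^{K+1}}{a_t^2-|\nabla a|^2}\,(a-c)_+ .$$
In both cases $w-\tilde w$ is Lipschitz and $\Box\tilde w\in L^2$ near the vertex.

We use Hörmander's propagation theorem [H, Theorem 26.1.4]: where $\Box\tilde w\in L^2$, the $H^1$ wave front set of $\tilde w$ is a union of null bicharacteristics. Every null line through the vertex continues into the outgoing cone, where $\tilde w$ is $H^1$. Hence $w$ is $H^1$ near the vertex.

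Near $(\alpha,\beta)=(s,\beta_0)$ the function $D_{\rm out}$ is Lipschitz, so $D_{\rm in}$ is $H^1$ there. By Fubini's theorem, $D_{\rm in}(\cdot,\beta_0)$ is $H^1$ near $s$ for almost every such $\beta_0$. The Cauchy–Schwarz inequality then gives (4.6).

**Step 4: the first and the last contact.** Let $P$ and $P'$ be the earliest and the latest contacts of level $c$ that belong to $\gamma_s$. They may coincide. Reversing time if necessary, we may assume that $P$ is incoming.

By property 3, these two contacts belong to a common ray at every nearby level. So their level functions from Step 2 are one and the same function $\ell$ of the ray parameter. Let $\sigma=\operatorname{sgn}\ell'(s)$. For small $\tau>0$ write
$$[\Phi]=\Phi(s+\sigma\tau)-\Phi(s-\sigma\tau).$$

Consider either of the two contacts, and suppose that it is incoming, with curve $\beta=b(\alpha)$. For a small fixed $\eta>0$ put
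$$I_-(\alpha)=\int_{b(s)-\eta}^{b(\alpha)}|m_{\rm in}|\,d\beta,\qquad I_+(\alpha)=\int_{b(\alpha)}^{b(s)+\eta}|m_{\rm in}|\,d\beta .$$
For an outgoing contact define $I_\pm$ in the same way, using $m_{\rm out}$ and exchanging $\alpha$ and $\beta$. We claim that, for some $\kappa>0$ and all small $\tau$,
$$[I_\pm]\ge\kappa\sqrt\tau .\tag{4.7}$$

Indeed, $|m_{\rm in}|$ is $\mathbf 1_{a>c}$ times a Lipschitz weight that is bounded below near the contact. Freezing this weight and the endpoint $b(\alpha)$ at $\alpha=s$ costs $O(\tau)$. Since $\sigma a_\alpha>0$, the increment of $\mathbf 1_{a>c}$ is nonnegative for every $\beta$ in the range of integration. Since $|a(s,\beta)-c|\le C|\beta-b(s)|^2$, this increment equals $1$ when $|\beta-b(s)|$ is less than a small multiple of $\sqrt\tau$. This proves (4.7).

No contact precedes $P$ on $\gamma_s$, and $K$ is even. So (4.4), (4.5) and (4.7) give
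$$[\ell^{(K+1)}]=r(P)^{-\nu}[I_-]+O(\tau)>0\tag{4.8}$$
for small $\tau$, with $I_-$ taken at $P$.

We now compute the same quantity at $P'$. If $P'$ is outgoing, the second formula in (4.4) gives
$$[\ell^{(K+1)}]=-r(P')^{-\nu}[I_+]+O(\tau)<0 .$$
If $P'$ is incoming, then no contact belongs to the outgoing half of $\gamma_s$, and Step 3 applies. Choose $\beta_0>\beta(P')$ satisfying (4.6), and write
$$D_{\rm in}(\alpha,\beta)\equiv D_{\rm in}(\alpha,\beta_0)-\int_\beta^{\beta_0}m_{\rm in}(\alpha,\beta')\,d\beta'.$$
No contact follows $P'$, so
$$[\ell^{(K+1)}]=-r(P')^{-\nu}[I_+]+o(\sqrt\tau)<0 .$$
Both cases contradict (4.8). This proves Proposition 6. ∎

## 5. Proofs of Theorem A and Corollary C

It remains to prevent a solution from drifting along a continuum of stationary states.

**Lemma 10.** *Let $y_0\ne0$. The set of $f\in\mathcal F$ for which $\mathcal N_n(f)$ contains a stationary solution $Q$ with $Q(0)=y_0$ is closed and nowhere dense.*

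*Proof.* The set is closed by compactness and Lemma 2. Suppose that $f$ is an interior point, with solution $Q$.

Put $\Phi(y)=\int_0^y(f(y')-y')\,dy'$. The function $E(r)=\frac12Q'(r)^2+\Phi(Q(r))$ satisfies $E'=-(d-1)Q'^2/r$. Since $Q$ is not constant, $Q''(0)\ne0$. Choose $r_3>0$ such that $Q$ and $Q'$ do not vanish on $(0,r_3]$. For $r\ge r_3$,
$$\Phi(Q(r))\le E(r_3)<\Phi(y_0).$$
So $Q(r)$ stays away from $y_0$ for $r\ge r_3$, and also from $-y_0$ if $f$ is odd. Consequently, for small $0<r_1<r_2$, the values in $Q([r_1,r_2])$ are taken only once. If $f$ is odd, their negatives are not taken at all.

Choose $R>r_3$ so large that, for $r\ge R$, all functions in $\mathcal B_n$ take values in a small interval around $0$ on which $f'<1$. Let $Q_1$ solve the same radial ODE on $[r_1,R]$, with $Q_1(R)=Q(R)$ and with $Q_1'(R)$ close to but different from $Q'(R)$. Using a cutoff whose transition lies inside $(r_1,r_2)$, glue $Q$ for $r\le r_1$ to $Q_1$ for $r\ge r_2$. Call the result $\tilde Q$. It is strictly monotone on $[r_1,r_3]$.

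Define $\tilde f$ on $\tilde Q([r_1,r_2])$ by $\tilde f(\tilde Q)=\tilde Q-\Delta\tilde Q$. In the odd class, make the symmetric change as well. Put $\tilde f=f$ elsewhere. Then $\tilde f$ is smooth and as close to $f$ as we wish, and $\tilde Q$ solves the ODE for $\tilde f$ on $[0,R]$.

Since $f$ is an interior point, uniqueness for the ODE shows that $\tilde Q$ extends to a stationary solution in $\mathcal N_n(\tilde f)$. On $r\ge R$, the $H^1$ functions $Q$ and $\tilde Q$ solve the same equation and have the same boundary value. Since $f'<1$ on their range, they coincide there. This contradicts $\tilde Q'(R)\ne Q'(R)$. ∎

*Proof of Theorem A.* Remove from $\mathcal R$ the sets of Lemma 10, for all $n$ and all rational $y_0\ne0$. A dense $G_\delta$ set remains. Let $f$ belong to it, and let $u$ be a bounded solution.

By Lemma 3 and Proposition 6, every weak limit point of $\vec u(t)$ as $t\to\infty$ has the form $(Q,0)$, with $Q\in\mathcal N_n(f)$ stationary. The set of these limit points is connected in the weak topology. On it, the map $Q\mapsto Q(0)$ is continuous by Lemma 2 and injective by ODE uniqueness. Its image is an interval containing no nonzero rational number, so it is a single point. Thus $Q$ is unique, and Lemma 3 gives the decomposition. ∎

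*Proof of Corollary C.* Wave packets tend weakly to zero as $t\to\pm\infty$. A solution with precompact trajectory is therefore nonradiating, and in case (A) so is $V$. By the local theory the solution lies in some $\mathcal B_n$. Propositions 5 and 6 now apply. ∎
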